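\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}
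\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{On the cone theorem for foliations in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a normal projective variety of dimension $n$ over an algebraically closed field of characteristic $p>0$, and let $\cF$ be an $\infty$-foliation of any rank on $X$.
We prove the cone theorem for $F$-pure foliated pairs $(X,\cF,\Delta)$: the negative extremal rays are discrete and are spanned by rational curves tangent to $\cF$, of length at most $2n$.
Neither resolution of singularities nor the MMP is assumed.
With no hypothesis on the singularities, we show that $X$ is covered by rational curves tangent to $\cF$ when $K_\cF+\Delta$ is not pseudo-effective.
We also prove the Bogomolov--McQuillan theorem for $\infty$-foliations.
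None of these results holds for foliations of any finite height.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

The birational geometry of complex foliations rests on a few theorems that produce rational curves along the leaves.
If $K_\cF$ is negative on a general complete intersection curve, then the variety is covered by rational curves tangent to $\cF$ (\cite{Miy87,SB92}).
On a smooth variety it is enough that $K_\cF$ is not pseudo-effective (\cite{CP19}).
If $\cF$ is regular along a curve on which $T_\cF$ is ample, then the leaves meeting that curve are algebraic and the general one is rationally connected (\cite{BM16,Bos01,KST07}).
Finally, the cone theorem describes the $K_\cF$-negative part of the Mori cone by tangent rational curves; see \cite{BM16} for rank one, \cite{Spi20} for corank one on threefolds, and \cite{ACSS21,CHLX23} for algebraically integrable foliations.

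In characteristic $p>0$, a foliation usually means a saturated subsheaf of $T_X$ closed under brackets and $p$-th powers. For these objects all of the above fails.
Bernasconi used a construction of Ekedahl \cite{Eke87} to find a canonical foliation with $-K_\cF$ ample on a surface which has no rational curves and whose Mori cone is not locally polyhedral (\cite[Theorem 1.1]{Ber23}).
Langer does obtain rational curves when $K_X+(p-1)K_\cF$ is negative on a suitable curve (\cite[Theorem 2.1]{Lan15}), but his theorem does not make them tangent to $\cF$.

Such a foliation determines its leaves only up to their first Frobenius neighbourhood.
An \emph{$\infty$-foliation} (\cite{Eke87,Gra23,Gra25}) determines them to all orders. It is a compatible sequence of purely inseparable quotients $\pi_e\colon X\to X_e$, one for each $e\geq0$.
Separable fibrations give examples. So do formal subgroups of algebraic groups, whose leaves need not be algebraic.
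Bernasconi asked whether the MMP is restored for $\infty$-foliations on surfaces, and McQuillan has a cone theorem in rank one for foliations given by infinitesimal groupoids (see \cite[\S 1]{Ber23} for both).
For fibrations, rational curves in the fibres are produced by Frobenius base change in \cite{Pat20} and \cite[\S 6]{Ben23}.
We know of no earlier cone theorem for foliations of arbitrary rank in positive characteristic.

Our main result is such a theorem, in every dimension and for every $p$.
The canonical divisor $K_\cF$ is defined in Definition \ref{d-canonical}. It accounts for the whole sequence of quotients, and it is the usual divisor of $(\det T_\cF)^*$ when $\cF$ is \emph{Ekedahl} in the sense of \cite{Gra25}.
The role of log canonicity is played by its Frobenius counterpart, $F$-purity along the leaves (Definition \ref{d-Fpure}).

\begin{theorem}[see Theorem \ref{t-cone}]\label{i-cone}
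Let $X$ be a normal projective variety of dimension $n$ over an algebraically closed field of characteristic $p>0$. Let $\cF$ be an $\infty$-foliation on $X$, and let $\Delta\geq0$ be such that $K_\cF+\Delta$ is a $\Q$-Cartier $\Q$-divisor.
Let $Z$ be the locus where $(X,\cF,\Delta)$ is not $F$-pure, and let $\NE(Z)\subseteq\NE(X)$ be the closed cone generated by the curves in $Z$.
Then there are countably many rational curves $R_i$ tangent to $\cF$, with $0<-(K_\cF+\Delta)\cdot R_i\leq2n$, such that
\[
\NE(X)=\NE(X)_{K_\cF+\Delta\geq0}+\NE(Z)+\sum_i\R_{\geq0}[R_i].
\]
For $A$ ample, only finitely many of the rays $\R_{\geq0}[R_i]$ are $(K_\cF+\Delta+A)$-negative.
\end{theorem}

The divisor $\pi_e^*K_{X_e}$ grows like $p^eK_\cF$, so one looks for rational curves on $X_e$.
For a fibration, Benozzo applies Bend and Break to $X_e$ and deduces from the boundedness of the resulting curves that they are vertical (\cite[\S 6]{Ben23}).
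We use this argument in Section \ref{s-tangent}. A foliation has no base to project to, so we replace that step with a noetherianity lemma: for rational curves of bounded degree, tangency can be tested on a single quotient.

The main difficulty comes from extremal rays whose supporting divisor is big.
We cannot quote a cone theorem on $X_e$. The results for singular pairs in positive characteristic concern low dimensions (see \cite{CTX15,Wal26}), and here $X_e$ need not even be $\Q$-Gorenstein.
Instead, we restrict the trace map of $\pi_e$ to a component $V$ of the null locus, by the method of $F$-adjunction (\cite{Sch09,CTX15}).
This bounds the canonical divisor of the normalisation of $\pi_e(V)$, up to an error independent of $e$ (Proposition \ref{p-adjunction}). The error vanishes after dividing by $p^e$.

Covering families of tangent curves exist with no condition on the singularities.

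\begin{theorem}[see Theorem \ref{t-uniruled}]
Let $(X,\cF,\Delta)$ be as above, and let $A$ be an ample $\Q$-divisor such that $K_\cF+\Delta+A$ is not pseudo-effective.
Then through a general point of $X$ there is a rational curve $R$ tangent to $\cF$ with $A\cdot R\leq2n$.
\end{theorem}

The curves that detect pseudo-effectivity may meet the singular locus of $X_e$, where the usual deformation estimate fails.
In Section \ref{s-BB} we bound the loss by N\'eron's smoothening process, and we use the differentiability of the volume to make it small.

For regular foliations we also obtain algebraic leaves. The algebraicity is proved by the counting argument of \cite{Bos01,BM16}.

\begin{theorem}[see Theorem \ref{t-BM}]
Let $\cF$ be an $\infty$-foliation on a normal projective variety $X$. Let $u\colon C\to X$ be a morphism from a smooth projective curve into the regular locus of $\cF$, with $u^*T_\cF$ ample.
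Then the leaves through the points of $u(C)$ are algebraic, and the closure of the general one is rationally chain connected.
\end{theorem}

No finite number of quotients is enough for any of these theorems.

\begin{example}\label{e-finite}
Fix $h\geq1$, an abelian surface $S$, a very ample line bundle $L$ on $S$ and a general $s\in H^0(S,L^{p^h})$.
Let $X\to S$ be the cover $z^{p^h}=s$. It is normal because $ds$ has finitely many zeros.
The fields $k(S)(z^{p^e})$, for $0\leq e\leq h$, define a foliation of height $h$.
It is regular, in the sense that the powers of $z$ give a local basis of $\cO_X$ over each quotient.
Its tangent bundle is locally generated by $\partial_z$, so it is the pull-back of $L$ and is ample.
However, $X$ contains no rational curves. For $h=1$ this is the example of \cite{Ber23}.
\end{example}

For Ekedahl foliations, the hypothesis on the singularities can be checked on the first quotient.

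\begin{corollary}[see Corollary \ref{c-final}]
Let $\cF$ be an Ekedahl $\infty$-foliation with $K_\cF$ $\Q$-Cartier on a normal projective variety $X$. Assume that $\cO_{X_1}\to\cO_X$ splits locally outside a finite set.
If there are no rational curves tangent to $\cF$, then $K_\cF$ is nef.
If $-K_\cF$ is ample, then $\NE(X)$ is generated by finitely many rational curves tangent to $\cF$.
\end{corollary}

We do not prove that $F$-purity can be replaced by log canonicity in Theorem \ref{i-cone}, and we do not construct contractions or flips.

\section{Notation and conventions}

\begin{itemize}
\item We work over an algebraically closed field $k$ of characteristic $p>0$. Varieties and curves are integral. Points are closed unless otherwise stated.
\item We always write $q=p^e$. The symbol $O(1)$ denotes a quantity bounded independently of $e$.
\item A set of curves is \emph{dense} in a variety if every non-empty open subset meets one of them.
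\item Let $Y$ be a normal projective variety of dimension $d\geq1$. A \emph{nef product} on $Y$ is a product $\gamma=H_1\cdots H_{d-1}$ of nef $\R$-Cartier classes. It can be intersected with any Weil divisor, and it is non-negative on effective ones.
\item If $\pi\colon Y\to Y'$ is a finite surjective morphism of normal varieties, duality gives
\begin{equation}\label{eq-duality}
\mathcal{H}om(\pi_*\cO_Y,\cO_{Y'})\simeq\pi_*\cO_Y(K_Y-\pi^*K_{Y'}).
\end{equation}
\item If moreover $\pi$ is purely inseparable and the varieties are projective, then $\pi$ factors a power of Frobenius. Hence $\pi^*$ is bijective on $\Q$-Cartier $\Q$-divisors and on $N^1$, and it identifies the ample, nef and pseudo-effective cones.
\item On a projective variety, curves of bounded degree with respect to an ample $\R$-divisor lie in finitely many numerical classes. We use this without comment.
\end{itemize}

\subsection{Bend and Break}

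\begin{theorem}[{\cite{MM86}, \cite[Proposition 3.5]{Deb01}}]\label{t-BB}
Let $Y$ be a projective variety and $M$ an ample $\Q$-divisor on it. Let $u\colon C\to Y$ be a non-constant morphism from a smooth projective curve, and let $\Sigma\subset C$ be a finite non-empty set.
If $\dim_{[u]}\Hom(C,Y;u|_\Sigma)\geq1$, then there is a rational curve $L$ meeting $u(\Sigma)$ with $M\cdot L\leq2\deg(u^*M)/|\Sigma|$.
\end{theorem}

\subsection{Base loci and volumes}

The augmented base locus $\mathbf{B}_+(H)$ of an $\R$-Cartier divisor $H$ is the stable base locus of $H-A'$, for any sufficiently small ample $\R$-divisor $A'$ such that $H-A'$ is a $\Q$-Cartier $\Q$-divisor. It is empty exactly when $H$ is ample.

\begin{theorem}[{\cite[Theorem 1.4]{Bir17}}]\label{t-Birkar}
Let $H$ be a nef $\R$-Cartier divisor on a projective variety. Then $\mathbf{B}_+(H)$ is the union of the subvarieties $V$ of positive dimension with $H^{\dim V}\cdot V=0$.
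\end{theorem}

In particular, every irreducible component $V$ of $\mathbf{B}_+(H)$ has positive dimension and satisfies $H^{\dim V}\cdot V=0$. Indeed, if $H|_V$ were big, the theorem applied to $H|_V$ would show that a general point of $V$ lies on no such subvariety.

\begin{theorem}[{\cite{BFJ09}, \cite{Cut15}}]\label{t-volume}
Let $Y$ be a projective variety of dimension $d$. The volume is continuous on $N^1(Y)$ and continuously differentiable on the big cone.
Its differential at a big class $\alpha$ is $d$ times the positive intersection product $\langle\alpha^{d-1}\rangle\in N_1(Y)$.
This class is a limit of classes $\nu_*(P^{d-1})$, where $\nu\colon Y'\to Y$ is a birational morphism from a projective variety and $P$ is an ample $\Q$-divisor on $Y'$.
\end{theorem}

\section{Foliations of infinite height}

In this section we describe the quotients attached to an $\infty$-foliation, together with their canonical divisors and trace maps. Then we define tangency and $F$-purity.
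Throughout, $X$ is a normal variety with function field $\KK$.

\subsection{Towers of quotients}

\begin{definition}[{cf.\ \cite{Gra23,Gra25}}]
An \textbf{$\infty$-foliation} $\cF$ of rank $r\geq1$ on $X$ is a sequence of subfields $\KK=\KK_0\supset\KK_1\supset\cdots$ such that, for all $e\geq0$,
\[
\KK_e=\KK_{e+1}\cdot\KK^{p^e}\quad\text{and}\quad[\KK_e:\KK_{e+1}]=p^r.
\]
We denote by $X_e$ the normal variety with the same topological space as $X$ and structure sheaf $\cO_X\cap\KK_e$. The natural morphism $\pi_e\colon X\to X_e$ is finite and purely inseparable.
The \textbf{tangent sheaf} $T_\cF\subseteq T_X$ consists of the derivations that vanish on $\KK_1$.
\end{definition}

If $X$ is projective, so is $X_e$.
The definition gives $\KK_j^p=\KK_{j+1}^p\KK^{p^{j+1}}\subseteq\KK_{j+1}$.

\begin{example}\label{e-examples}
(a) A separable dominant morphism $f\colon X\to T$ of positive relative dimension gives the $\infty$-foliation $\KK_e=k(T)\KK^q$. Up to twisting the base field, $X_e$ is the normalised base change of $f$ by the $e$-th Frobenius of $T$.

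(b) Let $X=\mathbb{G}_m^2$ and $\lambda\in\mathbb{Z}_p$. Choose integers $\lambda_e\equiv\lambda\bmod q$ and set $\KK_e=\KK^q(xy^{-\lambda_e})$. The leaf through $(1,1)$, as defined below, is $x=y^\lambda$. It is not algebraic if $\lambda\notin\Q$.
\end{example}

Fix a $p$-basis $x=(x_1,\dots,x_r)$ of $\KK$ over $\KK_1$.

\begin{lemma}\label{l-basis}
For every $j$, the elements $x_i^{p^j}$ form a $p$-basis of $\KK_j$ over $\KK_{j+1}$. Hence the monomials $x^\alpha$ with $0\leq\alpha_i<q$ form a basis of $\KK$ over $\KK_e$.
\end{lemma}

\begin{proof}
Suppose that $\KK_j=\KK_{j+1}(x^{p^j})$. Then $\KK^{p^{j+1}}\subseteq\KK_j^p\subseteq\KK_{j+2}(x^{p^{j+1}})$, so $\KK_{j+1}=\KK_{j+2}(x^{p^{j+1}})$. We conclude by induction and by counting degrees.
\end{proof}

Let $\Phi_e\colon\KK\to\KK_e$ be the $\KK_e$-linear map that takes the coefficient of $(x_1\cdots x_r)^{q-1}$.

\subsection{The canonical divisor}

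For an $r$-tuple $y$ of elements of $\KK_j$, put
\[
J_j(y):=\det\big(\partial y_b/\partial(x_a^{p^j})\big)_{a,b},
\]
where the derivations are those of $\KK_j$ over $\KK_{j+1}$.
Let $P$ be a prime divisor on $X$. The discrete valuation ring $\cO_{X_j,P}$ has a $p$-basis over $\cO_{X_{j+1},P}$: lift a $p$-basis of the residue field extension, and add a uniformiser if the extension is ramified.
By the chain rule, this $p$-basis minimises $\ord_PJ_j(y)$ among all $r$-tuples $y$ in $\cO_{X_j,P}$. Define a Weil divisor on $X$ by
\[
G_j:=-\sum_P\Big(\min_y\ord_PJ_j(y)\Big)P.
\]
The sum is finite because $x^{p^j}$ is such a $p$-basis on a dense open subset. Note that $\cO_X(G_0)\simeq(\det T_\cF)^*$.

Expanding $y$ in the basis of Lemma \ref{l-basis} shows that $J_{j+1}(y^p)=J_j(y)^p$. This has two consequences.
First, $G_{j+1}\geq pG_j$.
Second, replacing $x$ by another $p$-basis $x'$ adds the same principal divisor $\dv J_0(x')$ to every $p^{-j}G_j$.

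\begin{definition}\label{d-canonical}
The \textbf{canonical divisor} of $\cF$ is the increasing limit
\[
K_\cF:=\lim_{j\to\infty}p^{-j}G_j.
\]
It is a formal sum of prime divisors, possibly infinite, with coefficients in $\R\cup\{+\infty\}$.
If $X$ is projective and $\gamma$ is a nef product, we set $K_\cF\cdot\gamma:=\lim p^{-j}G_j\cdot\gamma$.
We say that $\cF$ is \textbf{Ekedahl} if $K_\cF=G_0$.

A \textbf{foliated pair} $(X,\cF,\Delta)$ is given by a $\Q$-Cartier $\Q$-divisor $D\geq K_\cF$. In this case $K_\cF$ is an $\R$-divisor, and we write $D=K_\cF+\Delta$.
\end{definition}

\begin{remark}
Our theorems are false with $G_0$ in place of $K_\cF$. Indeed, any field $\KK^p\subseteq\KK_1\subsetneq\KK$ can be written as $\KK^p(y_1,\dots,y_s)$ with the $y_i$ $p$-independent, so it extends to the $\infty$-foliation $\KK_e=\KK^q(y_1,\dots,y_s)$. This applies to Example \ref{e-finite}.
\end{remark}

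The formula for $K_{X_e}$ below goes back to \cite{Eke87,Gra25}. We include a proof because we need the trace map explicitly.

\begin{proposition}\label{p-trace}
Let $B_e:=(p-1)\sum_{j<e}G_j$. For $g\in\KK^*$, the map $\Phi_e(g\,\cdot\,)$ sends $\cO_X$ into $\cO_{X_e}$ on an open subset if and only if $\dv g\geq B_e$ there. Moreover,
\begin{equation}\label{eq-canonical}
\pi_e^*K_{X_e}\sim K_X+B_e\quad\text{and}\quad B_e\leq(q-1)K_\cF.
\end{equation}
\end{proposition}

\begin{proof}
For a $p$-basis $y$ of $\KK_j$ over $\KK_{j+1}$, let $\phi^y\colon\KK_j\to\KK_{j+1}$ take the coefficient of $(y_1\cdots y_r)^{p-1}$. Write $\phi_j$ when $y=x^{p^j}$, so that $\Phi_e=\phi_{e-1}\circ\cdots\circ\phi_0$.
The inverse Cartier operator on $\Omega^r_{\KK_j/\KK_{j+1}}$ is $p$-linear and does not depend on the $p$-basis. In coordinates, this says that
\begin{equation}\label{eq-Cartier}
\phi_j(g)=\phi^y\big(g\,J_j(y)^{p-1}\big).
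\end{equation}

By normality, we may work at the generic point of a prime divisor $P$.
Let $y$ be a $p$-basis of $\cO_{X_j,P}$ over $\cO_{X_{j+1},P}$. Then $\phi^y$ generates $\Hom(\cO_{X_j,P},\cO_{X_{j+1},P})$ as an $\cO_{X_j,P}$-module.
By \eqref{eq-Cartier}, $\phi^y=\phi_j(t_j\,\cdot\,)$, where $t_j=J_j(y)^{1-p}\in\KK_j$ is a local equation of $(p-1)G_j$.
By adjunction of $\Hom$, the composition of these generators generates $\Hom(\cO_{X,P},\cO_{X_e,P})$. This composition is $\Phi_e(t_0\cdots t_{e-1}\,\cdot\,)$, which proves the first assertion.
The linear equivalence follows from \eqref{eq-duality}, and the inequality from $G_j\leq p^jK_\cF$.
\end{proof}

\subsection{Leaves and tangent curves}

\begin{definition}
We say that $\cF$ is \textbf{regular} at $z\in X$ if the $p$-basis $x$ can be chosen in $\cO_{X,z}$ so that $K_\cF=0$ on a neighbourhood of $z$.
\end{definition}

The regular locus is open, and it is dense if $K_\cF$ has finite support.
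If $\cF$ is Ekedahl, it contains every smooth point of $X$ at which $T_\cF$ is a subbundle of $T_X$: take $x$ such that the $dx_i$ form a basis of $T_\cF^*$.

Near a regular point we have $B_e\leq0$. The coefficient of $x^\alpha$ in $g\in\cO_X$ is $\Phi_e\big(g\prod_ix_i^{q-1-\alpha_i}\big)$, so it lies in $\cO_{X_e}$ by Proposition \ref{p-trace}. Therefore
\begin{equation}\label{eq-regular}
\cO_X=\bigoplus_{0\leq\alpha_i<q}\cO_{X_e}x^\alpha\quad\text{and}\quad\cO_{X_e}=\cO_{X_{e'}}[x_1^q,\dots,x_r^q]\quad\text{for }e'\geq e.
\end{equation}
In particular $T_\cF$ is free there, with basis the $\partial/\partial x_i$.

After a translation, assume that the $x_i$ vanish at $z$. Let $\fm_e$ be the maximal ideal of $\cO_{X_e,z}$. Then $\cO_{X,z}/\fm_e\cO_{X,z}=k[x]/(x_1^q,\dots,x_r^q)$.
The inverse limit of these rings is a quotient $k[[x]]$ of $\widehat\cO_{X,z}$. It defines the \textbf{leaf} through $z$, a smooth formal subscheme of dimension $r$.
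The leaf is \textbf{algebraic} if its Zariski closure has dimension $r$.

We also need a notion of tangency for curves that avoid the regular locus.
For a curve $R\subseteq X$, let $d_e$ be the degree of $R\to\pi_e(R)$, so that $k(\pi_e(R))=k(R)^{d_e}$.
Since $\cO_{X_e}^p\subseteq\cO_{X_{e+1}}$, we have $d_{e+1}\leq pd_e$. Hence
\[
\delta_e(R):=p^e/d_e
\]
is a non-decreasing sequence of powers of $p$, starting from $1$.

\begin{definition}
The curve $R$ is \textbf{tangent} to $\cF$ if $\delta(R):=\lim_e\delta_e(R)$ is finite.
\end{definition}

In Example \ref{e-examples}(a), a tangent curve is contracted by $f$. Otherwise $k(\pi_e(R))$ would contain $k(f(R))$ for all $e$, and $d_e$ would be bounded.
On the regular locus the definition has the expected meaning.

\begin{lemma}\label{l-tangent}
Let $R$ be a curve through a regular point $z$. The following are equivalent:
\begin{itemize}
\item[(i)] $R$ is tangent to $\cF$;
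\item[(ii)] $\delta(R)=1$;
\item[(iii)] every branch of $R$ at $z$ lies in the leaf through $z$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\delta(R)=p^a$, then $\cO_{X_{e+a},z}$ maps into $k(R)^q$. By \eqref{eq-regular}, so does $\cO_{X_e,z}$. Thus (i) and (ii) are equivalent.

Let $\widehat\cO_{X,z}\to k[[t]]$ be a branch of $R$.
Under (ii) it sends $\fm_e$ into $(t^q)$ for all $e$, so it factors through the leaf.
Conversely, by \eqref{eq-regular} the image of $\cO_{X_e,z}$ in $k[[x]]$ consists of $q$-th powers. Hence under (iii) its image in $k(R)$ lies in $k(R)\cap k((t))^q=k(R)^q$.
\end{proof}

\subsection{\texorpdfstring{$F$}{F}-pure foliations}

\begin{definition}\label{d-Fpure}
A foliated pair $(X,\cF,\Delta)$ is \textbf{$F$-pure} at $z\in X$ if there are $e\geq1$ and $g\in\KK$ such that
\[
\Phi_e(g)=1\quad\text{and}\quad\dv g\geq(q-1)(K_\cF+\Delta)\ \text{ near }z.
\]
\end{definition}

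This is an open condition. It does not depend on $x$: by \eqref{eq-Cartier}, passing to $x'$ replaces $g$ by $gJ_0(x')^{q-1}$.
When $\KK_e=\KK^q$, it is the sharp $F$-purity of $(X,\Delta)$.

\begin{lemma}\label{l-iterate}
If the condition of Definition \ref{d-Fpure} holds for $e$ on an open subset, then it holds there for all positive multiples of $e$.
\end{lemma}

\begin{proof}
Suppose that $g$ works for $e$ and $h$ works for $e'$. Since $\KK_{e'}^q\subseteq\KK_{e+e'}$, expanding in monomials gives $\Phi_{e+e'}(gh^q)=\Phi_{e'}(h)^q=1$.
Moreover $(q-1)+q(p^{e'}-1)=p^{e+e'}-1$. So $gh^q$ works for $e+e'$.
\end{proof}

\begin{proposition}\label{p-Fpure}
Let $(X,\cF,\Delta)$ be a foliated pair with $\Delta=0$ near $z$. It is $F$-pure at $z$ in each of the following cases:
\begin{itemize}
\item[(a)] $\cF$ is regular at $z$;
\item[(b)] $\cF$ is Ekedahl and $\cO_{X_1,z}\to\cO_{X,z}$ splits as a map of $\cO_{X_1,z}$-modules.
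\end{itemize}
\end{proposition}

\begin{proof}
In case (a), take $e=1$ and $g=(x_1\cdots x_r)^{p-1}$.
In case (b), write the splitting as $\Phi_1(g\,\cdot\,)$. Then $\Phi_1(g)=1$, and $\dv g\geq B_1=(p-1)K_\cF$ near $z$ by Proposition \ref{p-trace}.
\end{proof}

\begin{example}
The splitting in (b) exists if $\pi_1$ is flat at $z$. It also exists if $\pi_1$ is locally the quotient by an action of $\mu_p^r$, since one can project onto the part of weight zero.
If $T_\cF$ is generated by $\partial$ and $\partial^p=a\partial$ for a unit $a$, then $1-a^{-1}\partial^{p-1}$ is a splitting.
On a smooth variety, these cases cover all log canonical $p$-closed foliations of rank one (\cite{Pos23}).
\end{example}

\section{Bend and Break through singular points}\label{s-BB}

The varieties $X_e$ are usually singular even when $X$ is smooth, and we have to deform curves that pass through their singular points.
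In this section $Y$ is a normal projective variety of dimension $d\geq1$.

Let $u\colon C\to Y$ be a morphism from a smooth projective curve of genus $g$, whose image meets the smooth locus of $Y$.
Let $j(u)$ be the length of the torsion of $u^*\Omega_Y$, and set
\[
\theta(u):=-\deg(u^*\Omega_Y/\mathrm{torsion})-d\,j(u).
\]
If $Y$ is smooth along $u(C)$, then $\theta(u)=-\deg u^*K_Y$.

\begin{lemma}\label{l-Neron}
We have $\dim_{[u]}\Hom(C,Y)\geq\theta(u)+d(1-g)$.
\end{lemma}

\begin{proof}
We use N\'eron's smoothening process (\cite[\S 3.3]{BLR90}).
Let $\cY\to C$ be obtained from $C\times Y$ by successively blowing up points, and let $\sigma$ be the section lifting the graph of $u$. We start with $\cY=C\times Y$.

Suppose that $\sigma^*\Omega_{\cY/C}$ has torsion at $c\in C$. Let $\cO=\cO_{C,c}$, with uniformiser $t$.
Near $\sigma(c)$, write $\cY=V(I)\subseteq\mathbb{A}^m_\cO$, with coordinates $z$ such that $\sigma$ is the origin.
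Then $(\sigma^*\Omega_{\cY/C})_c=\cO^m/\Lambda$, where $\Lambda$ consists of the linear parts of the elements of $I$.

Blow up $\sigma(c)$. The section lifts to the chart $z=tz'$. Let $I'$ and $\Lambda'$ be the ideal and the module of linear parts in this chart.
If $f\in I$ has linear part $\ell$, then $t^{-1}f(tz')\in I'$ has linear part $\ell$. If moreover $\ell\in t\cO^m$, then $t^{-2}f(tz')\in I'$ has linear part $t^{-1}\ell$. Hence
\[
\Lambda'\supseteq\Lambda+t^{-1}(\Lambda\cap t\cO^m)\supsetneq\Lambda.
\]
The generic fibre has not changed, so $\Lambda$ and $\Lambda'$ have the same saturation.
Thus the length of the torsion drops by at least one. Since $dz=t\,dz'$, the degree of the torsion-free quotient increases by exactly $d$.

After at most $j(u)$ blow-ups, $\sigma^*\Omega_{\cY/C}$ is locally free of rank $d$ and has degree at most $-\theta(u)$.
The flat morphism $\cY\to C$ is then smooth along $\sigma$. By \cite[Theorem II.1.7]{Kol96} and Riemann--Roch, its scheme of sections has dimension at least $\theta(u)+d(1-g)$ at $\sigma$.
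A section is determined by the induced morphism to $Y$, and the lemma follows.
\end{proof}

\begin{lemma}\label{l-break}
Assume that $\theta(u)>0$. Let $M$ be an ample $\R$-divisor, let $b>2d\deg(u^*M)/\theta(u)$, and let $U\subseteq Y$ be an open subset meeting $u(C)$.
Then there is a rational curve $L$ meeting $U$ with $M\cdot L\leq b$.
\end{lemma}

\begin{proof}
We may assume that $U$ is smooth. After adding a small ample divisor, we may assume that $M$ is a $\Q$-divisor.
Let $u_a$ be the composition of $u$ with the $k$-linear Frobenius of degree $p^a$ onto $C$. Its source has genus $g$, and $\theta(u_a)=p^a\theta(u)$.
For $a\gg0$, choose a set $\Sigma\subset u_a^{-1}(U)$ of $\lfloor p^a\theta(u)/d\rfloor-g$ points.
Fixing $u_a|_\Sigma$ imposes $d|\Sigma|$ equations, so by Lemma \ref{l-Neron} the deformations fixing it have dimension at least $d$.
Theorem \ref{t-BB} gives a rational curve meeting $U$, of degree at most $2p^a\deg(u^*M)/|\Sigma|$. This is less than $b$ for $a\gg0$.
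\end{proof}

Part (i) of the next result is the theorem of Miyaoka and Mori \cite{MM86}. In part (ii), the choice of curves is the one that underlies the duality theorem of \cite{BDPP13}.

\begin{proposition}\label{p-dense}
Let $M$ be an ample $\R$-divisor on $Y$.
\begin{itemize}
\item[(i)] Let $\gamma$ be a nef product with $K_Y\cdot\gamma<0$, and let $b>2d\,(M\cdot\gamma)/(-K_Y\cdot\gamma)$. Then the rational curves $L$ with $M\cdot L\leq b$ are dense in $Y$.
\item[(ii)] Let $N$ be a $\Q$-Cartier $\Q$-divisor such that $N-K_Y$ is $\Q$-linearly equivalent to an effective divisor. If $N+M$ is not pseudo-effective, then the rational curves $L$ with $M\cdot L\leq2d$ are dense in $Y$.
\end{itemize}
\end{proposition}

\begin{proof}
For (i), perturb the factors of $\gamma$ to ample rational classes, keeping both strict inequalities. A general complete intersection of very ample multiples avoids the singular locus and meets any given non-empty open subset. Apply Lemma \ref{l-break} to it.

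We now prove (ii). We may assume that $N\geq K_Y$.

\step{1} We find a negative curve class that has no contact with the singular locus.

The $d$-th Fitting ideal of $\Omega_Y$ vanishes exactly on the singular locus. Let $\mu\colon Y'\to Y$ be its blow-up, and let $E$ be the effective Cartier divisor that it defines on $Y'$. We omit $\mu^*$ from the notation.
Since $Y$ is normal and $\mu(E)$ has codimension at least two,
\begin{equation}\label{eq-vol}
\vol(\alpha+sE)=\vol(\alpha)\quad\text{for }\alpha\in N^1(Y)\text{ and }s\geq0.
\end{equation}
Let $t_0>1$ be the smallest number such that $N+t_0M$ is pseudo-effective, and put $v(t):=\vol(N+tM)$.
As $t$ decreases to $t_0$, $\log v(t)$ tends to $-\infty$, so $v'/v$ is unbounded above.
Choose $t>t_0$ with $v(t)<(t_0-1)v'(t)/d$, and let $\gamma:=\langle(N+tM)^{d-1}\rangle\in N_1(Y')$.
By Theorem \ref{t-volume}, equation \eqref{eq-vol} and the homogeneity of the volume,
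\[
E\cdot\gamma=0,\qquad M\cdot\gamma=v'(t)/d,\qquad(N+tM)\cdot\gamma=v(t).
\]
Therefore $(N+M+dE)\cdot\gamma=v(t)-(t-1)v'(t)/d<0$.

\step{2} We apply Bend and Break to curves approximating $\gamma$.

By Theorem \ref{t-volume}, $N+M+dE$ is negative on $\nu_*(P^{d-1})$, for some birational $\nu\colon Y''\to Y'$ and some very ample $P$.
Let $U\subseteq Y$ be a non-empty smooth open subset disjoint from the support of $N-K_Y$.
Let $C$ be the normalisation of a general complete intersection of $d-1$ members of $|P|$, and let $u\colon C\to Y$ be the induced morphism. Then $u(C)$ meets $U$.

Fitting ideals commute with base change, so $j(u)=\deg E|_C$.
For $m$ divisible enough, the map $(\wedge^d\Omega_Y)^{\otimes m}\to\cO_Y(mN)$ is an isomorphism on $U$. Hence $\deg(u^*\Omega_Y/\mathrm{torsion})\leq\deg u^*N$. It follows that
\[
\theta(u)\geq-\deg u^*N-d\deg E|_C>\deg u^*M,
\]
and Lemma \ref{l-break} applies with $b=2d$.
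\end{proof}

\section{Rational curves tangent to a foliation}\label{s-tangent}

A rational curve of very small degree on $X_e$ gives a curve on $X$ that is tangent to $\cF$ up to a high order. Here we show that, for large $e$, it is tangent to all orders.

In this section $X$ is a normal projective variety of dimension $n$ with an $\infty$-foliation $\cF$.
For $M\in N^1(X)$, let $M_e\in N^1(X_e)$ be the class with $\pi_e^*M_e=M$. For every curve $R\subseteq X$, the projection formula gives
\begin{equation}\label{eq-degree}
q\,M_e\cdot\pi_e(R)=\delta_e(R)\,M\cdot R.
\end{equation}

\subsection{Tangency in bounded families}

\begin{lemma}\label{l-noether}
Let $M$ be an ample $\R$-divisor and $b>0$. There is $e_0$ such that, if $e\geq e_0$ and $R$ is a rational curve with $\delta_e(R)\,M\cdot R\leq b$, then $\delta(R)=\delta_e(R)$.
\end{lemma}

\begin{proof}
Let $\cH\subseteq\Hom(\bP^1,X)$ be the open subscheme of morphisms that are birational onto their image and have $M$-degree at most $b$. It is of finite type.
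For $0\leq a\leq e$, let $\cH_{a,e}\subseteq\cH$ be the set of those $u$ whose image satisfies $\delta_e\leq p^a$.
This holds if and only if $\pi_e\circ u$ factors through the Frobenius of $\bP^1$ of degree $p^{e-a}$.
After embedding $X_e$ in a projective space, it says that the binary forms defining $\pi_e\circ u$ involve only exponents divisible by $p^{e-a}$. Hence $\cH_{a,e}$ is closed.

Since $\delta_e$ is non-decreasing, $\cH_{a,e+1}\subseteq\cH_{a,e}$. So for fixed $a$ these sets are eventually constant.
The degrees of curves are bounded away from zero, so only finitely many $a$ satisfy $p^aM\cdot R\leq b$ for some curve $R$.
Choose $e_0$ after which all the corresponding sequences are constant.
\end{proof}

Let $V\subseteq X$ be a subvariety of dimension $d\geq1$. We denote by $W$ and $W_e$ the normalisations of $V$ and $\pi_e(V)$, and again by $\pi_e$ the induced morphism $W\to W_e$.

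\begin{proposition}\label{p-tangent}
Let $M$ be an ample $\R$-divisor on $X$ and $b>0$.
Assume that, for every $b'>b$, there are infinitely many $e$ such that the rational curves $L\subseteq W_e$ with $q\,M_e\cdot L\leq b'$ are dense in $W_e$.
Then through a general point of $V$ there is a rational curve $R\subseteq V$ tangent to $\cF$ with $\delta(R)\,M\cdot R\leq b$.
\end{proposition}

\begin{proof}
The numbers $p^aM\cdot R$, where $a\geq0$ and $R$ is a curve, take finitely many values below any bound. Choose $b'>b$ such that none lies in $(b,b']$.
Take $e$ as in the hypothesis, and large enough for Lemma \ref{l-noether} to apply with the bound $b'$.

Given $L$ as in the hypothesis, let $R\subseteq V$ be the curve such that $\pi_e(R)$ is the image of $L$.
By L\"uroth's theorem $\pi_e(R)$ is rational. So is $R$, since $k(R)=k(\pi_e(R))^{1/d_e}$.
By \eqref{eq-degree}, $\delta_e(R)\,M\cdot R\leq q\,M_e\cdot L\leq b'$.
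Hence $R$ is tangent and $\delta(R)\,M\cdot R\leq b$.

So the tangent rational curves in $V$ satisfying this bound are dense in $V$. By the proof of Lemma \ref{l-noether}, they are parametrised by a constructible subset of $\cH$. Their union is therefore constructible, and it contains a dense open subset of $V$.
\end{proof}

\begin{corollary}\label{c-tangent}
Let $\gamma$ be a nef product on $W$ and let $c>0$. Assume that
\[
\pi_e^*K_{W_e}\cdot\gamma\leq-cq+O(1)
\]
for $e$ in an infinite set, and let $M$ be an ample $\R$-divisor on $X$.
Then through a general point of $V$ there is a rational curve $R\subseteq V$ tangent to $\cF$ with $\delta(R)\,M\cdot R\leq2d\,(M\cdot\gamma)/c$.
\end{corollary}

\begin{proof}
The factors of $\gamma$ descend to nef classes on $W_e$. Let $\gamma_e$ be their product. Pulling back to $W$ multiplies all intersection numbers by the same degree. So, for large $e$ in the given set,
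\[
\frac{q\,M_e\cdot\gamma_e}{-K_{W_e}\cdot\gamma_e}=\frac{q\,M\cdot\gamma}{-\pi_e^*K_{W_e}\cdot\gamma}\leq\frac{M\cdot\gamma}{c}+o(1).
\]
Apply Proposition \ref{p-dense}(i) to $W_e$ and $qM_e$, and then Proposition \ref{p-tangent}.
\end{proof}

\subsection{Covering families}

\begin{theorem}\label{t-uniruled}
Let $A$ be an ample $\Q$-divisor on $X$.
\begin{itemize}
\item[(i)] If $\gamma$ is a nef product with $K_\cF\cdot\gamma<0$, then through a general point of $X$ there is a rational curve $R$ tangent to $\cF$ with
\[
A\cdot R\leq2n\,\frac{A\cdot\gamma}{-K_\cF\cdot\gamma}.
\]
\item[(ii)] If $(X,\cF,\Delta)$ is a foliated pair and $K_\cF+\Delta+A$ is not pseudo-effective, then through a general point of $X$ there is a rational curve $R$ tangent to $\cF$ with $A\cdot R\leq2n$.
\end{itemize}
\end{theorem}

\begin{proof}
By \eqref{eq-canonical}, $\pi_e^*K_{X_e}\cdot\gamma\leq K_X\cdot\gamma+(q-1)K_\cF\cdot\gamma$. So (i) follows from Corollary \ref{c-tangent} with $V=X$.

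For (ii), let $D=K_\cF+\Delta$ and fix a Cartier divisor $A_0\geq K_X$.
Let $N$ be the $\Q$-Cartier $\Q$-divisor on $X_e$ with $\pi_e^*N=(q-1)D+A_0$. By \eqref{eq-canonical},
\[
\pi_e^*(N-K_{X_e})\sim_\Q\big((q-1)D-B_e\big)+(A_0-K_X)\geq0.
\]
Pushing forward, we see that $N-K_{X_e}$ is $\Q$-linearly equivalent to an effective divisor.
The classes $q^{-1}\pi_e^*(N+qA_e)$ converge to $D+A$, so $N+qA_e$ is not pseudo-effective for $e\gg0$.
Apply Proposition \ref{p-dense}(ii) with the ample class $qA_e$, and then Proposition \ref{p-tangent}.
\end{proof}

\begin{remark}
In case (ii) the regular locus is dense, so the curves lie in the leaves by Lemma \ref{l-tangent}. In particular, if $\cF$ has rank one, its general leaf is a rational curve.
\end{remark}

\section{Algebraicity of the leaves}

We use the graph construction of \cite{Bos01,BM16,KST07}.
The proof of rational connectedness in \cite{KST07} relies on the theorem of Graber, Harris and Starr in characteristic zero. Here we obtain chains of rational curves directly, by letting two marked points of a section collide.

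\begin{theorem}\label{t-BM}
Let $\cF$ be an $\infty$-foliation of rank $r$ on a normal projective variety $X$.
Let $u\colon C\to X$ be a morphism from a smooth projective curve into the regular locus of $\cF$, with $u^*T_\cF$ ample.
Then the leaf through $u(c)$ is algebraic for every $c\in C$, and its Zariski closure is rationally chain connected for general $c$.
\end{theorem}

\begin{proof}
\step{1} Let $N=u^*T_\cF$, let $g$ be the genus of $C$, and fix a divisor $G$ of degree $2g+1$ on $C$.
Ample bundles on curves are $p$-ample (\cite[Proposition 7.3]{Har66}). So, after composing $u$ with a power of Frobenius, we may assume that $N$ is a quotient of a direct sum of copies of $\cO_C(G)$. Then:
\begin{itemize}
\item[(a)] $H^1(C,N)=H^1(C,N(-c-c'))=0$ for all $c,c'\in C$;
\item[(b)] $\mathrm{Sym}^jN^*$ embeds in a direct sum of copies of $\cO_C(-jG)$.
\end{itemize}

\step{2} In this step we prove that the leaves are algebraic.

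The closed subschemes $C\times_{X_e}X\subseteq C\times X$ increase with $e$. Let $\cL$ be their union, a formal scheme supported on the graph of $u$.
By \eqref{eq-regular}, over a small affine open subset $U\subseteq C$ we have
\[
U\times_{X_e}X=\Spec\cO_C(U)[\xi]/(\xi_1^q,\dots,\xi_r^q),\qquad\xi_i=x_i-u^*x_i.
\]
Thus the ring of functions of $\cL$ over $U$ is $\cO_C(U)[[\xi]]$. The graph has normal bundle $N$ in $\cL$, and the fibre of $\cL$ over $c$ is the leaf through $u(c)$.

Let $Y\subseteq C\times X$ be the smallest closed subscheme containing $\cL$. It is integral, because the rings $\cO_C(U)[[\xi]]$ are domains, and $\dim Y\geq r+1$.
Let $A$ be an ample line bundle on $Y$, of degree $a$ on the graph. Filtering sections by their order of vanishing along the graph in $\cL$, we get
\[
h^0(Y,A^m)\leq\sum_{j\geq0}h^0\big(C,\mathrm{Sym}^jN^*\otimes A^m|_C\big).
\]
By (b), the terms with $j>ma$ vanish, and no non-zero section has a zero of order greater than $ma$.
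So each remaining term is at most $(ma+1)\operatorname{rk}\mathrm{Sym}^jN^*=O(m^r)$.
Hence $h^0(Y,A^m)=O(m^{r+1})$ and $\dim Y=r+1$.
Every fibre of $Y\to C$ has dimension $r$, so the leaves are algebraic.

\step{3} We show that the normalisation $Y^\nu\to C$ is smooth along a section $\sigma$ with normal bundle $N$.

The rings $\cO_C(U)[[\xi]]$ are normal and contain the corresponding affine rings of $Y$. So $\cL\to Y$ lifts to $Y^\nu$, and the graph lifts to a section $\sigma$.
For $c\in C$, the map $\widehat\cO_{Y^\nu,\sigma(c)}\to\widehat\cO_{C,c}[[\xi]]$ is surjective.
Its source is a domain, because $Y^\nu$ is a normal variety, and both rings have dimension $r+1$. Hence it is an isomorphism.

The generic fibre of $Y^\nu\to C$ is integral and has a smooth rational point, so it is geometrically integral.
Thus, for general $c$, the closure of the leaf through $u(c)$ is the image of the fibre $Y^\nu_c$.

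\step{4} We conclude by showing that every fibre of $Y^\nu\to C$ is rationally chain connected.

By (a), the scheme of sections is smooth at $\sigma$. Let $S$ be its component through $\sigma$.
Again by (a), the morphism
\[
S\times C\times C\to Y^\nu\times Y^\nu,\qquad(s,c,c')\mapsto(s(c),s(c'))
\]
is smooth at $(\sigma,c,c')$ for $c\neq c'$. In particular it is dominant.

Let $y,y'$ be points of the same fibre $Y^\nu_{c_0}$.
By dominance, there are a smooth pointed curve $(T,0)$ and a morphism $t\mapsto(s_t,c_t,c'_t)$ from $T\setminus\{0\}$ to $S\times C\times C$ such that $(s_t(c_t),s_t(c'_t))$ specialises to $(y,y')$ at $t=0$. Both $c_t$ and $c'_t$ specialise to $c_0$.
Resolve the rational map $C\times T\dashrightarrow Y^\nu$, $(c,t)\mapsto s_t(c)$, by blowing up points.
The fibre of the resolution over $(c_0,0)$ is a point or a connected union of rational curves.
It maps into $Y^\nu_{c_0}$, and its image contains $y$ and $y'$.
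\end{proof}

\section{The cone theorem}

In this section $(X,\cF,\Delta)$ is a foliated pair with $X$ projective of dimension $n$. We write $D=K_\cF+\Delta$, and $Z\subseteq X$ is the closed subset where the pair is not $F$-pure.
We keep the notation $W$ and $W_e$ of Section \ref{s-tangent}.

\subsection{Adjunction to a base locus}

We cut down the trace map until it restricts to a given subvariety, as is done for Frobenius splittings in \cite{Sch09,CTX15}. We treat each $e$ separately and only need a bound on the error, so no threshold has to be computed.

\begin{proposition}\label{p-adjunction}
Let $L$ be a Cartier divisor on $X$. Let $V\not\subseteq Z$ be an irreducible component of positive dimension of the base locus of $|L|$, where $V=X$ if $|L|$ is empty.
Let $\gamma$ be a nef product on $W$ with $L\cdot\gamma\leq0$. Then
\[
\pi_e^*K_{W_e}\cdot\gamma\leq q\,D\cdot\gamma+O(1)
\]
for $e$ in an infinite set.
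\end{proposition}

\begin{proof}
Let $\eta$ be the generic point of $V$, let $\fm\subseteq\cO_{X,\eta}$ be the maximal ideal, and let $\fb\subseteq\fm$ be the stalk of the base ideal of $|L|$.
Fix $c\geq1$ with $\fm^c\subseteq\fb$, and $m_0\geq1$ with $m_0D$ Cartier.
Fix an ample Cartier divisor $A_0$ such that:
\begin{itemize}
\item[(a)] $\cO_X(A_0-\lceil jD\rceil)$ is globally generated for $0\leq j<m_0$;
\item[(b)] $\mathcal{I}_V(A_0)$ is globally generated;
\item[(c)] $\mathfrak{c}(A_0)$ has a non-zero section, where $\mathfrak{c}\subseteq\cO_V$ is the conductor of $W\to V$.
\end{itemize}
None of these choices depends on $e$.
By Lemma \ref{l-iterate}, for infinitely many $e$ there is $g\in\KK$ with $\Phi_e(g)=1$ and $\dv g\geq(q-1)D$ near $\eta$. Fix such an $e$, and let $\fn\subseteq\cO_{X_e,\eta}$ be the maximal ideal.

For a Cartier divisor $N$, call an $\cO_{X_e}$-linear map $\psi\colon\pi_{e*}\cO_X(-N)\to\cO_{X_e}$ \emph{good} if it is surjective at $\eta$, that is, if its image there is not contained in $\fn$.

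\step{1} We construct a good map.

Write $q-1=am_0+j$ with $0\leq j<m_0$, and set $N_0:=am_0D+A_0$.
By (a), the sheaf $\cO_X(N_0-\lceil(q-1)D\rceil)$ is globally generated.
Hence $g=\sum_ih_if_i$, where the $h_i\in\KK$ are global sections of this sheaf and $f_i\in\cO_X(-N_0)_\eta$.
We have $\dv h_i+N_0\geq(q-1)D\geq B_e$. So, by Proposition \ref{p-trace}, $\Phi_e(h_i\,\cdot\,)$ maps $\cO_X(-N_0)$ into $\cO_{X_e}$ on all of $X$.
Since $\sum_i\Phi_e(h_if_i)=1$, one of these maps is good.

\step{2} We make the map compatible with $V$.

Given a good map on $\cO_X(-N)$ and a section $s\in H^0(X,L)$, precomposition with $s$ gives a map on $\cO_X(-N-L)$.
Repeat this for as long as some choice of $s$ gives a good map.
The process stops: the sections vanish at $\eta$, a power of $\fm$ lies in $\fn\cO_{X,\eta}$, and the maps are $\cO_{X_e}$-linear.
When it stops, after $\ell\geq0$ steps, the map sends $\fb\,\cO_X(-N)_\eta$ into $\fn$.

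Now do the same with sections of $\mathcal{I}_V(A_0)$. Since $\fm^c\subseteq\fb$, this stops after $i<c$ steps.
By (b), we end with a good map $\psi$ such that
\[
\psi\big(\fm\,\cO_X(-N)_\eta\big)\subseteq\fn,\qquad N=N_0+\ell L+iA_0.
\]

\step{3} We restrict the map to $V$ and normalise.

A function on $X_e$ that vanishes at $\eta$ vanishes on $\pi_e(V)$. Hence $\psi$ sends $\mathcal{I}_V(-N)$ into the ideal of $\pi_e(V)$, and it induces a non-zero map
$\pi_{e*}\cO_V(-N)\to\cO_{\pi_e(V)}$.
Precompose it with the map $\cO_W(-N-A_0)\to\cO_V(-N)$ given by (c), and compose it with the inclusion of $\cO_{\pi_e(V)}$ in $\cO_{W_e}$. The result is a non-zero map
\[
\pi_{e*}\cO_W(-N-A_0)\to\cO_{W_e}.
\]
It is $\cO_{W_e}$-linear, because it is linear over $k(W_e)$ at the generic point.
By \eqref{eq-duality}, $K_W-\pi_e^*K_{W_e}+(N+A_0)|_W$ is linearly equivalent to an effective divisor.
Intersecting with $\gamma$ and using $L\cdot\gamma\leq0$, we obtain
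\[
\pi_e^*K_{W_e}\cdot\gamma\leq K_W\cdot\gamma+am_0\,D\cdot\gamma+(c+1)A_0\cdot\gamma.
\]
Since $|q-am_0|\leq m_0$, this is the required estimate.
\end{proof}

\subsection{Extremal rays}

\begin{proposition}\label{p-face}
Let $A$ be an ample $\R$-divisor such that $H=D+A$ is nef but not ample. Assume that $H$ is positive on $\NE(Z)\setminus\{0\}$.
Then there is a rational curve $R$ tangent to $\cF$ with
\[
H\cdot R=0\quad\text{and}\quad0<-D\cdot R\leq2n/\delta(R).
\]
\end{proposition}

\begin{proof}
Let $V$ be an irreducible component of $\mathbf{B}_+(H)$, of dimension $d$. By Theorem \ref{t-Birkar}, $d\geq1$ and $H^d\cdot V=0$.
Let $\nu<d$ be the largest integer with $H^\nu\cdot A^{d-\nu}\cdot V>0$, and consider the nef product $\gamma:=H^\nu\cdot A^{d-1-\nu}$ on $W$. Then
\[
H\cdot\gamma=0\quad\text{and}\quad-D\cdot\gamma=A\cdot\gamma>0.
\]
The image of $\gamma$ in $N_1(X)$ is a non-zero limit of classes of effective $1$-cycles on $V$. Hence $V\not\subseteq Z$.

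Choose a small ample $\R$-divisor $A'$ and an integer $m>0$ such that $L:=m(H-A')$ is Cartier and $|L|$ has base locus $\mathbf{B}_+(H)$.
Then $L\cdot\gamma\leq0$, and Proposition \ref{p-adjunction} gives
\[
\pi_e^*K_{W_e}\cdot\gamma\leq-q\,A\cdot\gamma+O(1)
\]
for infinitely many $e$.
For $t>0$, apply Corollary \ref{c-tangent} with $M=tH+A$. Since $M\cdot\gamma=A\cdot\gamma$, we get a tangent rational curve $R$ with
\[
\delta(R)\,(tH+A)\cdot R\leq2d.
\]
In particular $A\cdot R\leq2d$, so the class of $R$ lies in a finite set independent of $t$.
For $t\gg0$ this forces $H\cdot R=0$, and then $-D\cdot R=A\cdot R$.
\end{proof}

\begin{theorem}\label{t-cone}
There are countably many rational curves $R_i$ tangent to $\cF$ such that:
\begin{itemize}
\item[(i)] $0<-(K_\cF+\Delta)\cdot R_i\leq2n/\delta(R_i)\leq2n$;
\item[(ii)] for every ample $\R$-divisor $A$, only finitely many of the rays $\R_{\geq0}[R_i]$ are negative on $K_\cF+\Delta+A$;
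\item[(iii)] $\NE(X)=\NE(X)_{K_\cF+\Delta\geq0}+\NE(Z)+\sum_i\R_{\geq0}[R_i]$.
\end{itemize}
\end{theorem}

\begin{proof}
Choose one curve $R_i$ in each numerical class of tangent rational curves satisfying (i).
If $(D+A)\cdot R_i<0$, then $A\cdot R_i<2n$. This proves (ii).

The cone $\NE(X)$ is the convex hull of its extremal rays. So, for (iii), it is enough to show that every $D$-negative extremal ray $\rho\not\subseteq\NE(Z)$ is spanned by some $R_i$.

Suppose first that $\rho$ is exposed, so that $\rho=\NE(X)\cap H^\perp$ for a nef $\R$-divisor $H$.
By Kleiman's criterion, $H-D$ is ample after replacing $H$ by a large multiple.
Moreover, $H$ is positive on $\NE(Z)\setminus\{0\}$. Proposition \ref{p-face} gives the required curve.

In general, $\rho$ is a limit of exposed rays $\rho_j$, by Straszewicz's theorem (\cite[Theorem 18.6]{Roc70}).
Choose an ample $A$ such that $\rho$ is $(D+A)$-negative.
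For $j\gg0$, the ray $\rho_j$ is $(D+A)$-negative and is not contained in the closed cone $\NE(Z)$, so it is spanned by some $R_i$.
By (ii), there are only finitely many such rays. Hence $\rho=\rho_j$ for $j\gg0$.
\end{proof}

\subsection{The case of a finite non-\texorpdfstring{$F$}{F}-pure locus}

A finite set contains no curves, so finitely many singular points of any kind do not affect the conclusion.

\begin{corollary}\label{c-final}
Assume that $(X,\cF,\Delta)$ is $F$-pure outside a finite set. This holds, for instance, if $\Delta=0$ and one of the following is true:
\begin{itemize}
\item[(a)] $\cF$ is regular outside a finite set;
\item[(b)] $\cF$ is Ekedahl and $\cO_{X_1}\to\cO_X$ splits locally outside a finite set.
\end{itemize}
Then:
\begin{itemize}
\item[(i)] if no rational curve is tangent to $\cF$, then $K_\cF+\Delta$ is nef;
\item[(ii)] if $-(K_\cF+\Delta)$ is ample, then $\NE(X)$ is generated by finitely many rational curves tangent to $\cF$;
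\item[(iii)] if $A$ is an ample Cartier divisor, then the smallest $t\geq0$ such that $K_\cF+\Delta+tA$ is nef is rational and at most $2n$.
\end{itemize}
\end{corollary}

\begin{proof}
Cases (a) and (b) follow from Proposition \ref{p-Fpure}.
Since $\NE(Z)=0$, Theorem \ref{t-cone} gives (i), and it gives (ii) on taking $A=-D/2$.
For (iii), assume that $t>0$. Then $t$ is the maximum of $(-D\cdot R_i)/(A\cdot R_i)$ over the finitely many rays that are negative on $D+\frac t2A$.
\end{proof}

\end{document}
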